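\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\epsilon}
\newcommand{\Po}{\mathsf R}
\newcommand{\Ex}{\mathsf E}
\newcommand{\hN}{\widehat N}

\title{Smoothed Poincar\'e Liftings and Maxwell Compactness\\ on Fractal Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the de Rham complex on bounded open subsets of $\R^n$ whose boundary may be fractal. We prove that such a set has a local extension operator that commutes with the exterior derivative and is bounded in $L^q$, $1<q<\infty$, if and only if it satisfies a corkscrew and Harnack chain condition in every homological degree. Quasiballs and Reifenberg flat domains qualify. On all these sets we obtain smoothed Poincar\'e liftings, regular decompositions and the Maxwell compactness property. We deduce discrete compactness and spectral convergence for $hp$ edge elements on prefractal polyhedra.
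\end{abstract}

\section{Introduction}

The resonances of a cavity $\Omega\subset\R^3$ are given by the Maxwell eigenvalue problem: find $u\in H(\curl,\Omega)\setminus\{0\}$ and $\omega\ge0$ with
\begin{equation}\label{evp}
(\mu^{-1}\curl u,\curl v)=\omega^2(\eps u,v)\qquad\forall v\in H(\curl,\Omega).
\end{equation}
The tensors $\eps,\mu$ are symmetric, bounded, measurable and uniformly positive definite. The spectral theory of \eqref{evp} and of its variant with essential boundary conditions rests on the \emph{Maxwell compactness property}, that is, on the compactness of\footnote{The subscript $0$ marks the closure of the test functions in the graph norm. We write $L^q\Lambda^k$ and $W^{1,q}\Lambda^k$ for spaces of $k$-forms, and $W^q_d\Lambda^k:=\{u\in L^q\Lambda^k: du\in L^q\Lambda^{k+1}\}$.}
\begin{equation}\label{mcp}
H(\curl,\Omega)\cap\eps^{-1}H_0(\Div,\Omega)\hookrightarrow L^2(\Omega)^3,\qquad
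H_0(\curl,\Omega)\cap\eps^{-1}H(\Div,\Omega)\hookrightarrow L^2(\Omega)^3 .
\end{equation}

This property was proved by Weck \cite{Wec} for piecewise smooth boundaries, by Weber \cite{Web} under a cone condition, and by Picard \cite{Pic} for weakly Lipschitz domains. Certain cusps and other model singularities are treated in \cite{Wit,PWW}, and mixed boundary conditions in \cite{BPS}. The finer tools of the theory have a similar range. Potentials that gain a derivative are known on Lipschitz domains \cite{MMM,CM}, and extension operators compatible with $d$ on Lipschitz and weakly Lipschitz domains \cite{HLZ,Lic,GS}.

Much more is known at the two ends of the de Rham complex. Jones \cite{Jon} extended Sobolev functions from locally uniform domains, which include snowflakes and quasiballs. Acosta, Dur\'an and Muschietti \cite{ADM} inverted the divergence on John domains. For the degrees in between, where $\curl$ belongs, we know of no counterpart. Magnetostatics on fractal cylinders is studied in \cite{CLV}. But for a general quasiball or Reifenberg flat domain in $\R^3$, to our knowledge, neither an extension theorem for $H(\curl)$, nor regular potentials, nor \eqref{mcp} has been available. Jones' condition does not suffice for \eqref{mcp}, see Remark~\ref{rem:counter}.

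We identify the condition that replaces it. Let $\Omega\subset\R^n$, $n\ge2$, be nonempty, bounded and open. Put $\delta(y):=\dist(y,\R^n\setminus\Omega)$, $\Omega^\rho:=\{y:\dist(y,\Omega)<\rho\}$, and
\[
N_a(x,r):=\{y\in B(x,ar):\ \delta(y)>r/a\},\qquad a\ge1,\ r>0 .
\]

\begin{definition}\label{def:hu}
$\Omega$ is \emph{homologically uniform} if for every $a\ge1$ there are $b=b(a)\ge a$ and $r_a>0$ such that, for all $\xi\in\partial\Omega$ and $0<r\le r_a$, the set $N_b(\xi,r)$ is nonempty and every reduced real singular cycle in $N_a(\xi,r)$ bounds in $N_b(\xi,r)$. We call $a\mapsto(b,r_a)$ a \emph{modulus} of $\Omega$.
\end{definition}

Nonemptiness is the corkscrew condition, and degree zero is the Harnack chain condition of \cite{JK}. Higher order conditions of this type originate in geometric function theory \cite{HY,Ale,Vai}.

\begin{definition}\label{def:ext}
A \emph{local commuting extension in $L^q$} consists of bounded linear maps $\Ex:L^q\Lambda^k(\Omega)\to L^q\Lambda^k(\Omega^\rho)$, $0\le k\le n$, for some $\rho>0$, with the following properties.
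\begin{enumerate}
\item[(a)] $\Ex u=u$ in $\Omega$, and $d\Ex u=\Ex du$ for all $u\in W^q_d\Lambda^k(\Omega)$.
\item[(b)] There is $\lambda\ge1$ such that for all $\xi\in\partial\Omega$ and $r>0$: if $u$ vanishes in $B(\xi,\lambda r)$, then $\Ex u$ vanishes in $B(\xi,r)$; if $u$ vanishes outside $B(\xi,r)$, then $\Ex u$ vanishes outside $B(\xi,\lambda r)$.
\end{enumerate}
\end{definition}

Our approach combines two earlier ideas.
\begin{enumerate}
\item Hiptmair \cite{Hip} proved discrete compactness for the $p$-version of edge elements with the smoothed Poincar\'e lifting of Costabel and McIntosh \cite{CM}, see also \cite{BCDDH}. Averaging a path integral over its base point makes it bounded and leaves its algebraic properties intact. The lifting then splits a field into a regular part and a gradient, and commuting interpolation and orthogonality dispose of the gradient, as in Kikuchi's argument \cite{Kik}. We follow this scheme. The liftings are discussed in Sect.~\ref{sec:lift}.
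\item Jones \cite{Jon} extends functions by reflecting Whitney cubes. Gmeineder and Schiffer \cite{GS}, whose work is the closest to our Sect.~\ref{sec:ext}, extend divergence-free fields from Lipschitz domains by a Whitney type formula with integrals over simplices.
\end{enumerate}
In a fractal domain the simplex spanned by reflected points need not stay inside, and there are no charts in which to repair this. We replace it by a real chain that is constructed from Definition~\ref{def:hu}.

\begin{theorem}\label{thm:A}
The following are equivalent.
\begin{enumerate}
\item[(i)] $\Omega$ is homologically uniform.
\item[(ii)] There is one operator $\Ex$ that is a local commuting extension in $L^q$ for all $1<q<\infty$.
\item[(iii)] There is a local commuting extension in $L^q$ for some $1<q<\frac n{n-1}$.
\end{enumerate}
If (i) holds, then $\rho$, $\lambda$ and the bounds for $\Ex$ in (ii) depend only on $n$ and the modulus.
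\end{theorem}

\begin{theorem}\label{thm:B}
Let $\Omega$ be homologically uniform and contained in a ball $D$, and let $1<q<\infty$. There are bounded linear maps $\Po_\Omega:L^q\Lambda^k(\Omega)\to W^{1,q}\Lambda^{k-1}(D)$ and $\mathsf K:L^q\Lambda^k(\Omega)\to W^{1,q}\Lambda^{k}(D)$ with
\begin{equation}\label{hom}
u=d\Po_\Omega u+\Po_\Omega du+\mathsf Ku\quad\text{in }\Omega\qquad\forall u\in W^q_d\Lambda^k(\Omega).
\end{equation}
Their bounds depend only on $n$, $q$, $D$ and the modulus. The complex $(W^q_d\Lambda^k(\Omega),d)$ has closed ranges and finite dimensional cohomology. For $n=3$ both embeddings \eqref{mcp} are compact.
\end{theorem}

The extension is the weak limit of commuting quasi-interpolation operators $\Ex_t$ on covers that have size $t$ in $\Omega$ and are graded outside. Their degrees of freedom are averaged integrals over chains that keep a distance from $\partial\Omega$. The averaging gives $L^q$ bounds, and Stokes' theorem gives commutation. Once a form is extended, the smoothed Poincar\'e lifting of a ball can be applied to it. The converse, in Sect.~\ref{sec:nec}, uses Poincar\'e liftings based at boundary points. Sect.~\ref{sec:disc} applies Theorem~\ref{thm:B} to edge elements.

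\begin{remark}
Theorem~\ref{thm:A} characterizes local extension. It does not characterize \eqref{mcp}, which also holds on some domains with cracks or cusps; Proposition~\ref{prop:seg} covers all continuous boundaries. The bound on $q$ in (iii) is needed: for $q\ge\frac n{n-1}$ a point is removable for $W^q_d$, but a punctured ball is not homologically uniform. We do not treat mixed boundary conditions.
\end{remark}

\section{Poincar\'e liftings}\label{sec:lift}

Let $D\subset\R^n$ be bounded, open and convex, and let $\Phi_D\in C_c^\infty(D)$ have integral one. With $\iota$ denoting contraction, the \emph{smoothed Poincar\'e lifting} of a $k$-form is
\begin{equation}\label{poi}
\Po u(x):=\int\Phi_D(y)\int_0^1s^{k-1}\,\iota_{x-y}\,u(y+s(x-y))\,ds\,dy ,
\end{equation}
and $\Po:=0$ for $k=0$. Put $\mathsf Mu:=\int\Phi_Du$ for $k=0$ and $\mathsf M:=0$ for $k>0$.

\begin{theorem}[Costabel and McIntosh {\cite[Sects.~3, 4]{CM}}]\label{thm:CM}
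For $1<q<\infty$ the map $\Po:L^q\Lambda^k(D)\to W^{1,q}\Lambda^{k-1}(D)$ is bounded, and $u=d\Po u+\Po du+\mathsf Mu$ for all $u\in W^q_d\Lambda^k(D)$.
\end{theorem}

We apply the same kind of averaging to integrals over simplices. Fix $\Phi\in C_c^\infty(B(0,1))$ with integral one, and let $\widehat\Omega:=\{(y,s)\in\R^{n+1}:0<s<\delta(y)\}$. For a locally integrable $k$-form $u$ on $\Omega$ define a $k$-form on $\widehat\Omega$ by
\[
\widehat u:=\int\Phi(z)\,F_z^*u\,dz,\qquad F_z(y,s):=y+sz .
\]
Thus the integral of $\widehat u$ over the simplex with vertices $(y_j,s_j)$ is a mean of the integrals of $u$ over the simplices with vertices $y_j+s_jz$.

\begin{lemma}\label{lem:hat}
The form $\widehat u$ is smooth, and $|\widehat u(y,s)|\le Cs^{-n}\int_{B(y,s)}|u|$. If $du$ is locally integrable, then $d\widehat u=\widehat{du}$.
\end{lemma}

\begin{proof}
The coefficients of $\widehat u$ are sums of integrals $\int\Phi(z)P(z)u_J(y+sz)\,dz$, where $P$ is a polynomial and $u_J$ a coefficient of $u$. Substituting $y'=y+sz$ gives smoothness and the bound. For smooth $u$ the last claim holds because pullbacks commute with $d$. The general case follows by local mollification.
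\end{proof}

For the converse in Theorem~\ref{thm:A} we need a lifting with a fixed base point, in which the integral runs outwards.

\begin{lemma}\label{lem:out}
Let $1<q<\frac n{n-1}$, and let $f\in L^q\Lambda^k(\R^n)$ be closed and vanish outside $B(\xi,r)$. If $k=0$, then $f=0$. Otherwise there is $\beta\in L^q\Lambda^{k-1}(\R^n)$, vanishing outside $B(\xi,r)$, with $d\beta=f$ in $\R^n\setminus\{\xi\}$.
\end{lemma}

\begin{proof}
For $k=0$ the function $f$ is constant, hence zero. Let $k\ge1$, $X(y):=y-\xi$ and $D_s(y):=\xi+s(y-\xi)$. Put
\[
\beta:=-\int_1^\infty s^{-1}D_s^*(\iota_Xf)\,ds .
\]
The integrand has $L^q$ norm $s^{k-2-n/q}\|\iota_Xf\|_{L^q}$. This is integrable, because $n/q>n-1\ge k-1$. Clearly $\beta$ vanishes outside $B(\xi,r)$. Cartan's formula gives $D_S^*f-f=d\int_1^Ss^{-1}D_s^*(\iota_Xf)\,ds$. On a compact subset of $\R^n\setminus\{\xi\}$, the form $D_S^*f$ vanishes for large $S$. Let $S\to\infty$.
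\end{proof}

\section{Homologically uniform sets}\label{sec:geo}

Definition~\ref{def:hu} extends to all centres $x\in\overline\Omega$, with $b^*(a):=b(3a)+2a$ in place of $b$ and for $r\le r_{3a}$. Indeed, if $\delta(x)\ge2ar$, then $N_a(x,r)$ is a ball. Otherwise there is $\xi\in\partial\Omega$ with $|x-\xi|<2ar$, and then $N_a(x,r)\subset N_{3a}(\xi,r)$ and $N_{b}(\xi,r)\subset N_{b+2a}(x,r)$.

\subsection{Examples}\label{sec:ex}

\emph{Convex sets.} Here $N_a(\xi,r)$ is convex. It is nonempty for large $a$ and small $r$, because $\Omega$ contains the cone with apex $\xi$ over a fixed ball.

\emph{Quasiballs.} These are the images $\Omega=f(\Omega_0)$ of a ball under a quasiconformal homeomorphism $f$ of $\R^n$. Their boundaries can be fractal surfaces \cite{Mey}. Such an $f$ and its inverse are $\eta$-quasisymmetric \cite[Chs.~10, 11]{Hei}: $|x-y|\le t|x-z|$ implies $|f(x)-f(y)|\le\eta(t)|f(x)-f(z)|$, where $\eta$ is a homeomorphism of $[0,\infty)$.

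Let $\xi=f(\xi_0)\in\partial\Omega$, pick $e=f(e_0)$ with $|e-\xi|=r$, and put $r_0:=|e_0-\xi_0|$. For $y\in N_b(\xi_0,r_0)$ and $\zeta\notin\Omega_0$ we get
\[
|f(y)-\xi|\le\eta(b)r,\qquad r\le|f(y)-\xi|+|f(y)-e|\le2\eta(b^2+b)\,|f(y)-f(\zeta)| .
\]
So $f(N_b(\xi_0,r_0))\subset N_{b'}(\xi,r)$, with $b'$ depending only on $b$ and $\eta$. The same holds for $f^{-1}$, and $r_0\to0$ uniformly as $r\to0$. Hence $\Omega$ is homologically uniform, with a modulus depending only on $n$, $\eta$ and $\operatorname{diam}\Omega$. The same comparison in bi-Lipschitz charts covers weakly Lipschitz domains.

\emph{Products.} For $\Omega_1\times\Omega_2$ we have $N_a\subset N^{(1)}_a\times N^{(2)}_a$ and $N^{(1)}_b\times N^{(2)}_b\subset N_{2b}$. By the K\"unneth formula, products of homologically uniform sets and intervals are homologically uniform.

\emph{Reifenberg flat domains.} Suppose that for all $\xi\in\partial\Omega$ and $R\le R_0$ there is a unit vector $\nu$ with
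\[
\{y\in B(\xi,R):(y-\xi)\cdot\nu>\tau R\}\subset\Omega\cap B(\xi,R)\subset\{y:(y-\xi)\cdot\nu>-\tau R\}.
\]
Let $16a^2\tau\le1$ and take $R=4ar$. The nonempty convex set $\{y\in B(\xi,ar):(y-\xi)\cdot\nu>r/(2a)\}$ then lies between $N_a(\xi,r)$ and $N_{4a}(\xi,r)$. So $b(a)=4a$ is admissible for these $a$. With this $b$, Sect.~\ref{sec:ext} uses Definition~\ref{def:hu} only for $n+1$ values of $a$, which depend only on $n$. Hence statement (ii) of Theorem~\ref{thm:A} holds for $\tau\le\tau(n)$, and therefore so does (i).

\subsection{Fillings of bounded size}

For the rest of this section and in Sect.~\ref{sec:ext}, $\Omega$ is homologically uniform. Define open subsets of $\widehat\Omega$ by
\[
\hN_a(x,r):=\Bigl\{(y,s):\ |y-x|<ar,\ \ \frac r{2a}<s<ar,\ \ \delta(y)-s>\frac r{2a}\Bigr\}.
\]
The projection $(y,s)\mapsto y$ maps $\hN_a$ onto $N_a$. Its fibres are intervals with continuously varying endpoints, so it is a homotopy equivalence.

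An \emph{affine chain} is a finite real combination of ordered affine simplices, which may be degenerate. Its norm $|c|$ is the sum of the absolute values of its coefficients.

\begin{lemma}[Filling]\label{lem:fill}
Let $a\ge1$, $a':=2b^*(a)$, $x\in\overline\Omega$ and $0<r\le r_{3a}$. Then $\hN_{a'}(x,r)\ne\emptyset$. Every reduced affine cycle $z$ of degree $k\le n-1$ in $\hN_a(x,r)$ is the boundary of an affine chain $c$ in $\hN_{a'}(x,r)$ with $|c|\le C|z|$. The constant depends only on $n$ and $a'$.
\end{lemma}

\begin{proof}
Write $b=b^*(a)$. The set $\hN_b$ is nonempty, and $z$ bounds a singular chain in it. Subdivide this chain finely and replace each simplex by the affine simplex with the same vertices. Since $z$ is affinely homologous to its subdivisions, we obtain $z=\partial c_0$ with an affine chain $c_0$ in $\hN_b$.

Let $S$ be the chain map that moves every vertex to a nearest point of the lattice $\ell\mathbb Z^{n+1}$, where $\ell:=r/(8b\sqrt{n+1})$. The prism operator $T$ satisfies $Sz-z=\partial Tz$ and $|Tz|\le(k+1)|z|$. The chains $Sc_0$ and $Tz$ lie within distance $r/(8b)$ of $\hN_b$, hence in $\hN_{2b}$.

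Consider the boundary matrix of all $(k+1)$-simplices with lattice vertices that are contained in $\hN_{2b}$. Its size and its integer entries are bounded in terms of $n$ and $b$, so only finitely many matrices occur. The chain $Sz=\partial Sc_0$ is in its range. Therefore $Sz=\partial c_1$ for a chain $c_1$ in $\hN_{2b}$ with $|c_1|\le C|Sz|\le C|z|$. Take $c:=c_1-Tz$.
\end{proof}

\section{Commuting extension}\label{sec:ext}

In this section constants depend only on $n$ and the modulus.

\subsection{Whitney forms and a chain map}

For a smooth, locally finite partition of unity $(\varphi_i)$ and a tuple $I=(i_0,\dots,i_l)$, the Whitney form \cite{Whi} is
\[
\varphi_I:=l!\sum_{m=0}^l(-1)^m\varphi_{i_m}\,d\varphi_{i_0}\wedge\dots\wedge d\varphi_{i_{m-1}}\wedge d\varphi_{i_{m+1}}\wedge\dots\wedge d\varphi_{i_l}.
\]
It is alternating in $I$. From $\sum_j\varphi_j=1$ we get
\begin{equation}\label{whit}
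d\varphi_I=\sum\nolimits_j\varphi_{jI},\qquad jI:=(j,i_0,\dots,i_l).
\end{equation}

With $a\mapsto a'$ as in Lemma~\ref{lem:fill}, put $a_0:=1'\ge2$ and $a_k:=(5a_{k-1})'$ for $1\le k\le n$. Choose $\rho>0$ so small that the lemma applies for $r\le\frac43\rho$ and $a=1,5a_0,\dots,5a_{n-1}$.

Fix $0<t\le\rho$. The function $h(y):=\max\{t,\dist(y,\Omega)\}$ is $1$-Lipschitz. Take a maximal family of points $x_i\in\R^n$ such that the balls $B(x_i,h_i/40)$, $h_i:=h(x_i)$, are disjoint. The balls $B(x_i,h_i/8)$ cover $\R^n$. The balls $B_i:=B(x_i,h_i/4)$ have bounded overlap, and $h_i\le\frac53h_j$ whenever $B_i$ meets $B_j$. So there is a smooth partition of unity with $\supp\varphi_i\subset B_i$ and $|\nabla\varphi_i|\le C/h_i$.

Keep the finitely many indices for which $B_i$ meets $\Omega^\rho$; they have $h_i\le\frac43\rho$. Let $\Sigma_k$ be the set of tuples $\sigma=(i_0<\dots<i_k)$ of such indices with $B_\sigma:=B_{i_0}\cap\dots\cap B_{i_k}\neq\emptyset$. Write $x_\sigma:=x_{i_0}$ and $h_\sigma:=h_{i_0}$, and let $\xi_\sigma$ be a point of $\overline\Omega$ nearest to $x_\sigma$. Then $|\xi_\sigma-x_\sigma|\le h_\sigma$ and $|\varphi_\sigma|\le Ch_\sigma^{-k}$.

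Call $\sigma$ \emph{deep} if $\delta(x_i)\ge2t$ for all $i\in\sigma$. In that case $h_\sigma=t$ and $\xi_\sigma=x_\sigma$.

\begin{lemma}\label{lem:chain}
There are affine $k$-chains $c(\sigma)$ in $\hN_{a_k}(\xi_\sigma,h_\sigma)$, for $\sigma\in\Sigma_k$ and $0\le k\le n$, with $\partial c(\sigma)=c(\partial\sigma)$ and $|c(\sigma)|\le C$. For deep $\sigma$, $c(\sigma)$ is the simplex with vertices $(x_i,t)$, $i\in\sigma$.
\end{lemma}

\begin{proof}
This is the acyclic carrier construction, with bounds. Faces of deep tuples are deep. For deep $\sigma$ the prescribed simplex lies in $\hN_2(\xi_\sigma,t)$ and has the right boundary. For any other $\sigma\in\Sigma_0$ let $c(\sigma)$ be a point of $\hN_{a_0}(\xi_\sigma,h_\sigma)$.

Let $k\ge1$, suppose that $c$ is defined in lower degrees, and let $\sigma\in\Sigma_k$ not be deep. Each face $\tau$ of $\sigma$ satisfies $\frac35\le h_\tau/h_\sigma\le\frac53$ and $|\xi_\tau-\xi_\sigma|\le\frac{10}3h_\sigma$. Hence $\hN_a(\xi_\tau,h_\tau)\subset\hN_{5a}(\xi_\sigma,h_\sigma)$ for all $a\ge1$. So $c(\partial\sigma)$ is a reduced cycle of bounded norm in $\hN_{5a_{k-1}}(\xi_\sigma,h_\sigma)$. Lemma~\ref{lem:fill} provides $c(\sigma)$.
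\end{proof}

\subsection{Quasi-interpolation operators}

For $u\in L^1\Lambda^k(\Omega)$ define
\begin{equation}\label{Et}
\Ex_tu:=\sum_{\sigma\in\Sigma_k}\Bigl(\int_{c(\sigma)}\widehat u\Bigr)\varphi_\sigma\qquad\text{in }\Omega^\rho .
\end{equation}

\begin{lemma}\label{lem:Et}
The operators $\Ex_t$ have the following properties.
\begin{enumerate}
\item $d\Ex_tu=\Ex_tdu$ if $du\in L^1$.
\item $\|\Ex_tu\|_{L^q(\Omega^\rho)}\le C\|u\|_{L^q(\Omega)}$ for $1\le q<\infty$.
\item Definition~\ref{def:ext}(b) holds for $r\ge t$, with $\lambda$ independent of $t$.
\item If $u\in C_c^\infty\Lambda^k(\Omega)$, then $\Ex_tu\to u$ as distributions in $\Omega$ for $t\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $k<n$. By \eqref{whit},
\[
d\Ex_tu=\sum_{\sigma\in\Sigma_{k+1}}\Bigl(\int_{c(\partial\sigma)}\widehat u\Bigr)\varphi_\sigma .
\]
Lemma~\ref{lem:chain}, Stokes' theorem and Lemma~\ref{lem:hat} turn the coefficient into $\int_{c(\sigma)}\widehat{du}$.

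2. Put $a:=a_n$ and $A_\sigma:=N_{2a}(\xi_\sigma,h_\sigma)$. If $(y,s)\in\hN_a(\xi_\sigma,h_\sigma)$, then $s>h_\sigma/(2a)$ and $B(y,s)\subset A_\sigma$. The simplices of $c(\sigma)$ have diameter at most $Ch_\sigma$. So Lemma~\ref{lem:hat} gives
\begin{equation}\label{point}
|\Ex_tu(y)|\le C\sum_{\sigma:\,y\in B_\sigma}h_\sigma^{-n}\int_{A_\sigma}|u| .
\end{equation}
The sum has a bounded number of terms. By H\"older's inequality, $\|\Ex_tu\|_{L^q}^q\le C^q\sum_\sigma\int_{A_\sigma}|u|^q$.

It remains to bound the overlap of the sets $A_\sigma$. Let $y'\in A_\sigma$. Then $|x_\sigma-y'|\le(2a+1)h_\sigma$. Either $h_\sigma=t$, or $\xi_\sigma\in\partial\Omega$ and hence $h_\sigma/(2a)<\delta(y')<2ah_\sigma$. In both cases the disjointness of the balls $B(x_i,h_i/40)$ leaves a bounded number of possibilities for $\sigma$.

3. The set $A_\sigma\cup B_\sigma$ has diameter at most $Ch_\sigma$. Let $\xi\in\partial\Omega$ and $r\ge t$. If $B_\sigma$ meets $B(\xi,r)$, then $h_\sigma\le\frac43r$. If $A_\sigma$ meets $B(\xi,r)$ in a point $y'$, then $h_\sigma<2a\delta(y')<2ar$. In either case $A_\sigma\cup B_\sigma\subset B(\xi,\lambda r)$ for a suitable $\lambda$. Now use \eqref{point}.

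4. Let $y$ range over a compact subset of $\Omega$ and let $t$ be small. Every $\sigma$ with $y\in B_\sigma$ is deep, and the restriction of $\widehat u$ to $\{s=t\}$ is a mollification of $u$. Let $[\sigma]$ be the simplex with vertices $x_i$, $i\in\sigma$, and regard $u(y)$ as a constant form. Then
\[
\Ex_tu(y)=\sum_\sigma\Bigl(\int_{[\sigma]}u(y)\Bigr)\varphi_\sigma(y)+O(t).
\]
Whitney interpolation on a simplex reproduces constant forms. Pulling this identity back by $y\mapsto(\varphi_i(y))_i$ shows that the sum is $u(y)(Dg_t(y)\,\cdot,\dots,Dg_t(y)\,\cdot)$, where $g_t:=\sum_i\varphi_ix_i$. Locally in $\Omega$, the maps $g_t$ converge uniformly to the identity and have bounded gradients. So the minors of $Dg_t$ converge weakly-$*$ to those of the identity matrix \cite[Ch.~8]{Dac}. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}, (i)$\Rightarrow$(ii)]
By Lemma~\ref{lem:Et}(2) there is a sequence $t\to0$ along which $\Ex_t$ converges in the weak operator topology of $L^2$, in all degrees. Call the limit $\Ex$. Test forms are dense in $L^q$ and in its dual, so the uniform bounds give weak operator convergence in every $L^q$, $1<q<\infty$. Properties 1--3 pass to the limit. Property 4 gives $\Ex u=u$ in $\Omega$ for test forms, and then for all $u$ by density.
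\end{proof}

\section{Necessity}\label{sec:nec}

The implication (ii)$\Rightarrow$(iii) is trivial. Now assume only that $\Ex$ is a local commuting extension in $L^q$, with $1<q<\frac n{n-1}$. Forms of degree $-1$ are zero by convention.

\begin{lemma}\label{lem:loc}
Let $\xi\in\partial\Omega$ and $\lambda r<\rho$. If $w\in L^q\Lambda^k(\Omega)$ is closed and vanishes outside $B(\xi,r)$, then $w=d\beta$ in $\Omega$ for some $\beta\in L^q\Lambda^{k-1}(\Omega)$ that vanishes outside $B(\xi,\lambda r)$.
\end{lemma}

\begin{proof}
The form $\Ex w$ is closed and vanishes outside $B(\xi,\lambda r)$, whose closure lies in $\Omega^\rho$. Extend it by zero, apply Lemma~\ref{lem:out}, and note that $\xi\notin\Omega$.
\end{proof}

We patch these potentials along a boundary layer, by a variant of Weil's argument \cite{Wei}.

\begin{lemma}[Potentials in a boundary layer]\label{lem:layer}
There is $L\ge1$, depending only on $n$ and $\lambda$, with the following property. Let $G$ be a ball and $0<s\le\rho/L$. Let $w\in L^q\Lambda^k(\Omega)$ be closed, with $w=0$ on $\{y:\delta(y)>s,\ \dist(y,G)<Ls\}$. Then there is $\beta\in L^q\Lambda^{k-1}(\Omega)$ with $\beta=0$ on $\{\delta>Ls\}$ and $d\beta=w$ in $\Omega\cap G$.
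\end{lemma}

\begin{proof}
Put $\kappa_{n+1}:=0$, $\kappa_l:=\lambda(\kappa_{l+1}+4)$ for $l=n,\dots,0$, and $L:=\kappa_0+2n+3$. Take a smooth partition of unity on $\R^n$ with $\supp\varphi_i\subset B(z_i,s)$, where the $z_i$ form a lattice. Let
\[
J_l:=\{i:\dist(z_i,G)<(\kappa_0+2+2l)s\},\qquad w_I:=\varphi_I\wedge w .
\]

Call a tuple $I$ \emph{active} if its entries are distinct and the balls $B(z_i,s)$, $i\in I$, have a common point $y\in\Omega$ with $\delta(y)\le s$. In that case fix $\xi_I\in\partial\Omega$, independent of the order of $I$, with $|\xi_I-z_i|<2s$ for all $i\in I$. Subtuples of active tuples are active. If $I$ has entries in $J_l$ and $jI$ is active, then $jI$ has entries in $J_{l+1}$ and $|\xi_{jI}-\xi_I|<4s$. If $I$ has entries in $J_l$, $l\le n$, the hypothesis on $w$ and \eqref{whit} give
\begin{equation}\label{dw}
w_I=0\ \text{ unless $I$ is active},\qquad dw_I=\sum\nolimits_jw_{jI}.
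\end{equation}
Here and below, sums run over active tuples only.

By descending induction on $l$ we construct $\beta_I\in L^q\Lambda^{k+l-1}(\Omega)$ for all $I=(i_0,\dots,i_l)$ with entries in $J_l$. These forms will be alternating in $I$, zero for inactive $I$, zero outside $B(\xi_I,\kappa_ls)$ for active $I$, and they will satisfy
\begin{equation}\label{zig}
d\beta_I=w_I-\sum\nolimits_j\beta_{jI}\qquad\text{in }\Omega .
\end{equation}
For $l>n-k$ take $\beta_I=0$. Let $l\le n-k$, let $I$ be active, and denote the right hand side of \eqref{zig} by $\gamma_I$. By \eqref{dw} and the induction hypothesis,
\[
d\gamma_I=\sum_jw_{jI}-\sum_j\Bigl(w_{jI}-\sum_m\beta_{mjI}\Bigr)=\sum_{j,m}\beta_{mjI}=0,
\]
since $\beta_{mjI}$ is antisymmetric in $m,j$. Moreover, $\gamma_I$ vanishes outside $B(\xi_I,(\kappa_{l+1}+4)s)$. Lemma~\ref{lem:loc} provides $\beta_I$. We do this for one ordering of $I$ and extend by alternation. For inactive $I$ both sides of \eqref{zig} vanish. This completes the induction.

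Put $\beta:=\sum_{i\in J_0}\beta_i$. It vanishes where $\delta>\kappa_0s$. Now sum \eqref{zig} over $i\in J_0$. On $\Omega\cap G$ we have $\sum_{i\in J_0}w_i=w$. The terms $\beta_{ji}$ with $j\in J_0$ cancel in pairs. Those with $j\notin J_0$ vanish outside $B(z_j,(\kappa_1+2)s)$, which does not meet $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}, (iii)$\Rightarrow$(i)]
Given $a\ge1$, put $b:=3La+4\lambda a+2$ and $r_a:=\rho/(2\lambda a)$. Let $\xi\in\partial\Omega$, $r\le r_a$, $s:=3r/b$ and $G:=B(\xi,2\lambda ar)$. Then $Ls\le r/a\le\rho$, and the $Ls$-neighbourhood of $G$ lies in $B(\xi,br/2)$. We write $N_a,N_b$ for $N_a(\xi,r),N_b(\xi,r)$.

If $N_b$ were empty, Lemma~\ref{lem:layer} would apply to the $0$-form $w=1$ and give $w=0$ in $\Omega\cap G$. So $N_b\ne\emptyset$.

Let $\alpha$ be a smooth closed $k$-form on $N_b$, with $0\le k\le n-1$. Choose a Lipschitz function $\chi$ with compact support in $N_b$ that equals $1$ on $\{y\in B(\xi,br/2):\delta(y)\ge s\}$. Lemma~\ref{lem:layer} applies to $w:=d(\chi\alpha)$. With the resulting $\beta$, the form $\alpha':=\chi\alpha-\beta\in L^q\Lambda^k(\Omega)$ is closed in $\Omega\cap G$ and equals $\alpha$ on $N_a$.

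Take $\theta\in C_c^\infty(G)$ with $\theta=1$ on $B(\xi,\lambda ar)$. Then $d(\theta\alpha')$ belongs to $L^q$ and vanishes in $B(\xi,\lambda ar)$. By Definition~\ref{def:ext}, $\Ex(\theta\alpha')$ is closed in the ball $B(\xi,ar)$, and it equals $\alpha$ on $N_a$. Hence $\alpha$ is exact on $N_a$ if $k\ge1$, and constant there if $k=0$.

Distributions and smooth forms compute the same cohomology. By de Rham's theorem, every reduced real $k$-cycle in $N_a$ therefore bounds in $N_b$. Open subsets of $\R^n$ have no homology in degrees $k\ge n$.
\end{proof}

\section{Maxwell compactness}\label{sec:comp}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\Ex$ be as in Theorem~\ref{thm:A}(ii) and put $\chi(y):=\max\{0,1-2\dist(y,\Omega)/\rho\}$. For $u\in W^q_d\Lambda^k(\Omega)$, the form $\chi\Ex u$ belongs to $W^q_d\Lambda^k(\R^n)$, and $d(\chi\Ex u)=\chi\Ex du+d\chi\wedge\Ex u$. Theorem~\ref{thm:CM} on $D$ gives \eqref{hom} and the bounds, with
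\[
\Po_\Omega u:=\Po(\chi\Ex u),\qquad\mathsf Ku:=\Po(d\chi\wedge\Ex u)+\mathsf M(\chi\Ex u).
\]
With $\mathsf Z:=\Po_\Omega d+\mathsf K$ we obtain the regular decomposition
\begin{equation}\label{reg}
u=\mathsf Zu+d\Po_\Omega u .
\end{equation}
By Rellich's theorem on $D$, both $\mathsf Z$ and $\Po_\Omega$ are compact from $W^q_d\Lambda^k(\Omega)$ to $L^q$. The remaining steps are the usual consequences of such a decomposition.

Suppose the range of $d$ is not closed. Then there is a bounded sequence $u_j$ with $du_j\to0$ and $\dist_{L^q}(u_j,\ker d)=1$. A subsequence of $\mathsf Zu_j$ converges in $L^q(\Omega)$. Its limit lies in $\ker d$, because $d\mathsf Zu_j=du_j$. But \eqref{reg} gives $\dist_{L^q}(\mathsf Zu_j,\ker d)=1$, a contradiction. So the ranges are closed. On each cohomology space the compact map $\mathsf Z$ induces the identity, so these spaces are finite dimensional.

Finally let $q=2$, and let $\eps$ be a symmetric, bounded, measurable, uniformly positive definite tensor acting on $k$-forms. Let $d^*$ be the Hilbert space adjoint of $d$ with domain $W^2_d\Lambda^{k-1}(\Omega)$. Equip
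\[
\mathcal X^k:=\{u\in W^2_d\Lambda^k(\Omega):\ \eps u\in\operatorname{dom}d^*\}
\]
with the graph norm. If $u_j\rightharpoonup0$ in $\mathcal X^k$, then by \eqref{reg}
\[
(\eps u_j,u_j)=(\eps u_j,\mathsf Zu_j)+(d^*\eps u_j,\Po_\Omega u_j)\to0 .
\]
So $\mathcal X^k$ embeds compactly in $L^2$. On any open subset of $\R^3$, $\operatorname{dom}d^*$ is $H_0(\Div)$ for $k=1$ and $H_0(\curl)$ for $k=2$. The case $k=1$ is the first embedding in \eqref{mcp}. The case $k=2$, with $\eps^{-1}$ in place of $\eps$, gives the second.
\end{proof}

Cusps violate Definition~\ref{def:hu}, but a lifting along parallel segments still yields compactness. Recall that $\Omega$ has the \emph{segment property} if every boundary point has a neighbourhood $U$ and a vector $e$ with $y+se\in\Omega$ for all $y\in\overline\Omega\cap U$ and $0<s<1$. This holds whenever $\Omega$ is locally the subgraph of a continuous function.

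\begin{proposition}\label{prop:seg}
If a bounded open set has the segment property, then $\mathcal X^k$ embeds compactly in $L^2$ for all $k$.
\end{proposition}

\begin{proof}
Let $u_j\rightharpoonup0$ in $\mathcal X^k$. Multiplying by cutoff functions and using the preceding proof on balls, we get $u_j\to0$ in $L^2_{\rm loc}(\Omega)$. Let $U,e$ be as above and $0\le\theta\in C_c^\infty(U)$. On $\Omega\cap U$ put $\mathsf P_su:=\int_0^s\iota_eu(\cdot+s'e)\,ds'$. Then $\|\mathsf P_su\|_{L^2}\le Cs\|u\|_{L^2}$ and $u=u(\cdot+se)-d\mathsf P_su-\mathsf P_sdu$. Hence
\[
(\eps u_j,\theta u_j)=(\eps u_j,\theta u_j(\cdot+se))-(d^*\eps u_j,\theta\mathsf P_su_j)+(\eps u_j,d\theta\wedge\mathsf P_su_j-\theta\mathsf P_sdu_j).
\]
The first term tends to zero, since $(\overline\Omega\cap\supp\theta)+se$ is a compact subset of $\Omega$. The other terms are $O(s)$ uniformly in $j$. Let $j\to\infty$, then $s\to0$, and sum over a partition of unity.
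\end{proof}

\begin{remark}\label{rem:counter}
Jones' condition does not imply \eqref{mcp}, even for trivial topology. Let $c_j:=(2^{-j},0,2^{-j})$, $j\ge1$. From $(-1,1)^2\times(0,1)$ remove the closed balls $K_j$ with centre $c_j$ and radius $2^{-j}/10$, together with thin closed vertical cylinders that join them to the bottom face. The obstacles are well separated and each can be bypassed at every scale, so the resulting domain $\Omega$ is uniform, however thin the cylinders are.

Let $\phi_j=\phi(2^j(\cdot-c_j))$ be a bump that equals $1$ near $K_j$ and is supported in the doubled ball. Lines have zero capacity in $\R^3$. So for thin enough cylinders there are cutoffs $\psi_j$ such that $v_j:=2^{j/2}\psi_j\nabla\phi_j$ is a test field in $\Omega$, with $\|\curl v_j\|_{L^2}\le1$ and $\|v_j-2^{j/2}\nabla\phi_j\|_{L^2}\to0$. The fields $g_j:=2^{-j/2}\nabla|x-c_j|^{-1}$ are divergence free and bounded in $L^2(\Omega)$, and $(v_j,g_j)\to4\pi$. Hence the projections of $v_j$ onto $(\nabla H^1_0(\Omega))^\perp$ are bounded in $H_0(\curl)\cap H(\Div)$ and tend to zero weakly, but not strongly.
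\end{remark}

\section{Discrete compactness}\label{sec:disc}

Consider a conforming tetrahedral mesh of a Lipschitz polyhedron, and a degree $p\ge1$. Let $\mathcal S$ be the Lagrange space of degree $p+1$. Let $\mathcal W$ be N\'ed\'elec's edge element space with local spaces $\mathcal P_p^3+\mathcal P_p^3\times x$. We use projection based interpolation in the following form.

\begin{theorem}[{\cite{MR}, \cite[Sect.~8]{MS}}]\label{thm:MR}
There are projections $\Pi^0$ onto $\mathcal S$ and $\Pi^1$ onto $\mathcal W$ that act element by element and satisfy $\Pi^1\nabla=\nabla\Pi^0$. Here $\Pi^0$ is defined on piecewise $H^2$ functions in $H^1$, and $\Pi^1$ on fields in $H(\curl)$ that are piecewise $H^1$ together with their $\curl$. On an element $T$ of diameter $h_T$,
\[
\|\nabla(v-\Pi^0v)\|_{L^2(T)}\le C\frac{h_T}p|v|_{H^2(T)},\qquad\|z-\Pi^1z\|_{H(\curl,T)}\le C\frac{h_T}p\|z\|_{H^2(T)} .
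\]
The constant depends only on the shape regularity of $T$ and an upper bound for $h_T$.
\end{theorem}

The next lemma and its proof are the central step of \cite{Hip}, here without the logarithmic factor, as in \cite{MR}.

\begin{lemma}\label{lem:Hip}
If $z\in H^1(T)^3$ and $\curl z\in\mathcal P_p^3$, then $\|z-\Pi^1z\|_{L^2(T)}\le Ch_Tp^{-1}|z|_{H^1(T)}$.
\end{lemma}

\begin{proof}
Let $\Po_T$ be the lifting \eqref{poi} on $T$, transported from a reference tetrahedron. By \eqref{poi}, $\Po_T\curl z$ belongs to the local edge element space. By Theorem~\ref{thm:CM}, $z=\nabla v+\Po_T\curl z$ with $|v|_{H^2(T)}\le C|z|_{H^1(T)}$. Hence $z-\Pi^1z=\nabla(v-\Pi^0v)$.
\end{proof}

Now let $\Omega$ and $\Omega_j$, $j\in\mathbb N$, be subsets of a ball $D\subset\R^3$ on which $\eps$ and $\mu$ are given. We assume the following.
\begin{enumerate}
\item $\Omega$ and all $\Omega_j$ are homologically uniform with a common modulus.
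\item The symmetric differences satisfy $|\Omega_j\triangle\Omega|\to0$, and each compact subset of $\Omega$ lies in $\Omega_j$ for large $j$.
\item The $\Omega_j$ are Lipschitz polyhedra with uniformly shape regular meshes. The meshwidths $h_j$ and degrees $p_j$ satisfy $h_j/p_j\to0$.
\end{enumerate}
The Lipschitz constants of the $\Omega_j$ may blow up. An example is the Koch snowflake times an interval, with its usual prefractals. These are products of an interval with quasidisks of uniformly bounded dilatation, so Sect.~\ref{sec:ex} applies. We do not claim that every homologically uniform set has such an approximation.

Let $\mathcal S_j,\mathcal W_j$ be the finite element spaces on $\Omega_j$, and put
\[
X_j:=\{u\in\mathcal W_j:(\eps u,\nabla v)=0\ \forall v\in\mathcal S_j\},\qquad
X:=\{u\in H(\curl,\Omega):(\eps u,\nabla v)=0\ \forall v\in H^1(\Omega)\}.
\]
Let $\omega_{j,1}\le\omega_{j,2}\le\dots$ and $\omega_1\le\omega_2\le\dots$ be the eigenfrequencies of \eqref{evp} on $X_j$ and $X$, repeated by multiplicity. They include all nonzero eigenfrequencies on $\mathcal W_j$ and on $H(\curl,\Omega)$, respectively. Below, fields and their curls are each extended by zero to $D$.

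\begin{theorem}\label{thm:disc}
Every sequence $u_j\in X_j$ with $\sup_j\|u_j\|_{H(\curl,\Omega_j)}<\infty$ has a subsequence that converges in $L^2(D)^3$ to an element of $X$. Moreover, $\omega_{j,m}\to\omega_m$ for every $m$.
\end{theorem}

\begin{proof}
\emph{Compactness.} By \eqref{reg} on $\Omega_j$ we have $u_j=z_j+\nabla y_j$ in $\Omega_j$, with $z_j$ and $y_j$ bounded in $H^1(D)$. Pass to a subsequence such that $u_j$ and $\curl u_j$ converge weakly in $L^2(D)$, $z_j\to z$ in $L^2(D)$, and $y_j\rightharpoonup y$ in $H^1(D)$. By Assumption~2, the limit $u$ of $u_j$ vanishes outside $\Omega$, $\curl u_j\rightharpoonup\curl u$, and $u=z+\nabla y$ in $\Omega$.

For $v\in C^\infty(\overline D)$ we have $(\eps u_j,\nabla v)=(\eps u_j,\nabla(v-\Pi^0v))\to0$. Such $v$ are dense in $H^1(\Omega)$ by Theorem~\ref{thm:A}, so $u\in X$.

On $\Omega_j$ the field $\curl z_j=\curl u_j$ is piecewise polynomial, and $y_j$ is piecewise $H^2$. Hence $u_j=\Pi^1z_j+\nabla\Pi^0y_j$. The orthogonality in the definition of $X_j$ and Lemma~\ref{lem:Hip} yield
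\[
(\eps u_j,u_j)=(\eps u_j,\Pi^1z_j)=(\eps u_j,z_j)+O(h_j/p_j)\to(\eps u,z)=(\eps u,u).
\]
Together with weak convergence this gives $u_j\to u$ in $L^2(D)$.

\emph{Approximation.} Let $u\in X$. Extend it to $\chi\Ex u\in H(\curl,\R^3)$, approximate by smooth fields, and interpolate. Theorem~\ref{thm:MR}, Assumption~2 and a diagonal argument give $v_j\in\mathcal W_j$ with $v_j\to u$ and $\curl v_j\to\curl u$ in $L^2(D)$.

Let $g_j$ be the $\eps$-orthogonal projection of $v_j$ onto $\nabla\mathcal S_j$. Any weak limit point $g$ of $(g_j)$ vanishes outside $\Omega$. In $\Omega$ it is the gradient of a function in $H^1_{\rm loc}(\Omega)$. Truncating this function shows that $g$ lies in the closure of $\nabla H^1(\Omega)$, so $(\eps u,g)=0$. Therefore $(\eps g_j,g_j)=(\eps v_j,g_j)\to0$. The fields $v_j-g_j\in X_j$ thus converge to $u$ together with their curls.

\emph{Eigenvalues.} By Theorem~\ref{thm:B} the problem on $X$ has discrete spectrum. Approximating its first $m$ eigenfunctions and using the min--max principle gives $\limsup_j\omega_{j,m}\le\omega_m$.

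Conversely, take a subsequence that realizes $\liminf_j\omega_{j,m}$. Along a further subsequence, the first $m$ discrete $\eps$-orthonormal eigenfunctions converge in $L^2(D)$ to an $\eps$-orthonormal system in $X$, and their curls converge weakly. By weak lower semicontinuity, the Rayleigh quotient on the span of this system is at most $\liminf_j\omega_{j,m}^2$. Hence $\omega_m\le\liminf_j\omega_{j,m}$.
\end{proof}

\end{document}
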